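\documentclass[letterpaper,leqno]{article}
\usepackage{a4,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{art}[thm]{}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\breve{\mathbb Q}_\ell}
\newcommand{\Fb}{\overline{\mathbb F}_\ell}
\newcommand{\dR}{{\rm dR}}
\newcommand{\HK}{{\rm HK}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\proof}{\noindent{\bf Proof: \/}}
\newcommand{\qed}{{\hfill $\square$}}

\title{Finiteness of algebraic cycle classes \linebreak in Kummer towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $U$ be a non-empty Zariski open subset of $\Gm$ over $\C$, with coordinate $t$, and let $f:X\to U$ be a smooth projective morphism. Let $U_d\to U$ be the Kummer cover $u^d=t$ and let $X_d:=X\times_UU_d$. We write $A^p(X_d)\subset H^{2p}(X_d,\Q)$ for the span of the classes of algebraic cycles of codimension $p$. In general, the Betti numbers of $X_d$ grow linearly with $d$. We show that the algebraic part of the cohomology stops growing, in every codimension:

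\begin{thm}\label{main}
There is an integer $d_1\geq1$ such that the pull-back
$$A^p(X_{\gcd(d,d_1)})\longrightarrow A^p(X_d)$$
is bijective for all $d$ and $p$. In particular, $\dim A^p(X_d)$ is bounded independently of $d$.
\end{thm}

There is no hypothesis on the monodromy or on the degenerate fibres, and the fibres of $f$ may be disconnected. The theorem therefore applies to every smooth projective variety over the function field $K$ of a complex curve and to every non-constant $t\in K$. It shows that the Abel--Jacobi image of the homologically trivial cycles over $K(t^{1/d})$ has bounded rank modulo the constant part (Corollary \ref{normal}).

The problem goes back to the study of divisors on elliptic surfaces. There it asks whether the Mordell--Weil rank over $\C(t^{1/d})$ is bounded (see \cite{El}, \cite{Ul2}). This fails in positive characteristic \cite{Ul1}. Over $\C$, boundedness was proved by Shioda \cite{Sh} for Delsarte surfaces, and by Stiller \cite{St} and Fastenberg \cite{Fa} under numerical conditions on the singular fibres. Berger \cite{Ber} and Ulmer--Zarhin \cite{UZ} treated certain fibrations dominated by products of curves. Silverman \cite{Si} and Ellenberg \cite{El} obtained bounds over fields of constants which are not algebraically closed. In higher codimension, we know of no earlier result for general families. Hodge numbers alone do not decide the question, since the space of complex classes of type $(p,p)$ usually grows linearly with $d$.

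The proof takes place at a prime $\ell$ which divides $d$. A cycle class splits into eigenclasses $\delta_a$ for the group of the cover. Each $\delta_a$ is determined by finitely many $\ell$-adic Mellin coefficients, attached to the points of $\Gm\setminus U$. When $a/d$ lies in a suitable interval, the Hodge filtration imposes a linear equation on these coefficients. Cycle classes also lie in Hyodo--Kato cohomology, and we deduce from this an exact formula for the action of inertia, which relates the coefficients for different $a$. We obtain many equations for a single vector, and a zero estimate shows that they force it to vanish.

Playing the crystalline structure against the Hodge filtration goes back to Berthelot and Ogus \cite{BO}. The localization in \S3 is an $\ell$-adic form of the principle of stationary phase (compare \cite{La}, \cite{LS}). The computation in \S4 is modelled on the degeneration of Fermat curves to Artin--Schreier curves and on Dwork's treatment of Gauss sums (see \cite{CM}, \cite{Dw}).

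The necessary Hodge theory is collected in \S2. The Mellin coefficients are introduced in \S3, and the action of inertia on them is computed in \S4. In \S5, we prove the zero estimate and the orthogonality theorem, which is the main step. Theorem \ref{main} and its corollaries follow in \S6.

\vspace{3mm}

\centerline{\it Terminology}

Tate twists are omitted. The group of $n$-th roots of unity is $\mu_n$. On $\C_\ell$, we normalize $|\ell|=\ell^{-1}$ and $\log\ell=0$, and we fix $\pi$ with $\pi^{\ell-1}=-\ell$. The completion of the maximal unramified extension of $\Q_\ell$ is $\Qb$. Affinoids always carry their overconvergent (dagger) structure. For an operator $B$ and $k\geq0$, we put
$$(B)_k:=B(B+1)\cdots(B+k-1),\qquad (B)_{-k}:=\big((B-1)\cdots(B-k)\big)^{-1}.$$

\section{Parabolic cohomology}

We fix $p$ and assume that $f$ has pure relative dimension. Let $\Gm\setminus U=\{t_1,\dots,t_h\}$. The local system $V:=R^{2p-1}f_*\Q$ is semisimple \cite{De}. We fix a polarization $\langle\ ,\ \rangle$ of this variation of Hodge structure. The associated algebraic connection is $(H,\nabla)$, its Hodge filtration is $F^\bullet$ and its rank is $m$. We identify local subsystems of $V_\C$ with subconnections of $H$.

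\begin{art}\rm\label{zucker}
For a local subsystem $L\subset V_\C$, let $P_d(L)\subset H^1(U_d,L)$ consist of the classes which vanish near every puncture of $U_d$. They are represented by algebraic $L$-valued $1$-forms which have a formal meromorphic primitive at every puncture. A $1$-form is called {\it decaying} if, near every puncture with local parameter $z$, its coefficients in a flat basis are $O(|z|^\varepsilon)\,dz/z$ on sectors, for some $\varepsilon>0$. We use the following results of Zucker \cite{Zu}.
\begin{itemize}
\item[(a)] $P_d(V)$ is the weight $2p$ part of $H^1(U_d,V)$. It is a pure Hodge structure, functorial in $V$. Up to a scalar, it is polarized by
$$(\alpha,\beta):=\sum_x\Res_x\langle\alpha,\beta_x\rangle,$$
where $x$ ranges over the punctures and $\beta_x$ is a local primitive of $\beta$.
\item[(b)] Let $Z_d\subset A^p(X_d)$ be the space of classes which vanish on the fibres. The Leray spectral sequence identifies $Z_d$ with a space of rational classes of type $(p,p)$ in $P_d(V)$.
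\item[(c)] A decaying algebraic form with values in $F^pH$ is square integrable, and it defines a class in $F^{p+1}P_d(V_\C)$. It is therefore orthogonal to $Z_d$.
\end{itemize}
For $\delta\in Z_d$ and $a\in\Z/d\Z$, we put
\begin{equation}\label{eigen}
\delta_a:=\frac1d\sum_{\zeta\in\mu_d}\zeta^{-a}[\zeta]^*\delta,
\end{equation}
where $[\zeta]^*u=\zeta u$. We take $0\leq a<d$. Then $\delta_a$ is represented by $u^a\eta_a$ for an algebraic $H$-valued form $\eta_a$ on $U$.
\end{art}

\begin{lem}\label{forms}
Let $L\subset V_\C$ be a complex subvariation with $P_d(L)\neq0$ for some $d$. Then there are an open interval $J\subset(0,1)$ and an algebraic $1$-form $\omega\neq0$ on $U$, with values in $F^pL$ or in $F^p\overline L$, such that $t^{-s}\omega$ is decaying for all $s\in J$.
\end{lem}

\proof Let $E$ be one of the bundles $F^kL$, $F^k\overline L$ with $k\geq p$. Its parabolic degree is the integral of the first Chern form of the Hodge metric. By Griffiths' curvature formula, this degree is non-negative, and it vanishes only if $E$ is flat (see \cite{Sch}, \cite{Sim}).

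Let $E(s)$ be the extension of $E$ to $\Pone$ whose local sections $g$ satisfy $t^{-s}g=O(|z|^\varepsilon)$ at the punctures. Let $\alpha_{x,\nu}(s)\in(0,1]$, for $1\leq\nu\leq{\rm rk}\,E$, be the exponents of $t^{-s}E(s)$ at $x\in\Pone\setminus U$. Then $\deg E(s)={\rm pardeg}\,E-\sum\alpha_{x,\nu}(s)$. The sheaf $\Omega^1(\log)$ of logarithmic forms has degree $h$, so Riemann--Roch gives
$$\chi\big(E(s)\otimes\Omega^1(\log)\big)={\rm pardeg}\,E+\sum_{i,\nu}(1-\alpha_{t_i,\nu})+\sum_\nu\big(1-\alpha_{0,\nu}(s)-\alpha_{\infty,\nu}(s)\big).$$
The exponents at the $t_i$ do not depend on $s$. Those at $0$ and $\infty$ are translated by $-s$ and $s$ modulo $1$, so the last sum has mean zero over $s\in(0,1)$. The sheaf $E(s)$ changes only at finitely many $s$. If the Euler characteristic has positive mean, we therefore obtain $J$ and $\omega$.

Otherwise, every such $E$ is flat and has unipotent monodromy at all $t_i$. Then the Hodge components of $F^pL$ and $F^p\overline L$ are flat and unitary, so their monodromy at the $t_i$ is trivial. Since the weight is $2p-1$, we have $L=F^pL\oplus\overline{F^p\overline L}$. Hence $L$ extends to a semisimple quasi-unipotent local system on $\Gm$, which becomes constant on a Kummer cover. As $H^1(\Pone,\C)=0$, this gives $P_d(L)=0$ for all $d$, a contradiction. \qed

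\vspace{3mm}

Let $\mathcal E$ be the endomorphism algebra of the local system $V$. It is semisimple and carries a polarizable Hodge structure of weight $0$ \cite{De}. Its Hodge classes form the semisimple algebra $\mathcal A$ of endomorphisms of the variation $V$.

\begin{lem}\label{primitive}
Let $e$ be a primitive idempotent of $\mathcal A_\C$ and let $\delta\in Z_d$. If $\varphi\delta_a=0$ for some non-zero $\varphi\in\mathcal E_\C e$, then $e\delta_a=0$.
\end{lem}

\proof The Mumford--Tate group $G$ of $\mathcal E$ is reductive. It acts by algebra automorphisms, with invariants $\mathcal A$. Let $\mathfrak n_a\subset\mathcal E_\C$ be the annihilator of $\delta_a$. As $\delta_a$ has type $(p,p)$, the left ideal $\mathfrak n_a$ is stable under the Hodge cocharacter. By \eqref{eigen}, automorphisms of $\C$ permute the ideals $\mathfrak n_a$. Hence $\mathfrak n_a$ is stable under all ${\rm Aut}(\C)$-conjugates of this cocharacter, and so under $G_\C$.

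Thus $\mathfrak n:=\mathfrak n_a\cap\mathcal E_\C e$ is a non-zero $G_\C$-stable left ideal. The elements $e'\in\mathfrak n$ with $xe'=x$ for all $x\in\mathfrak n$ form a non-empty affine space. The reductive group $G_\C$ has a fixed point $e'$ in it. This is a non-zero element of the minimal left ideal $\mathcal A_\C e$, and hence $e\in\mathcal A_\C e'\subset\mathfrak n_a$. \qed

\section{Mellin coefficients}

In \S\S3--5, we fix an open interval $J\subset(0,1)$ and an algebraic $1$-form $\omega$ on $U$, with values in $F^pH$, such that $t^{-s}\omega$ is decaying for all $s\in J$.

\begin{art}\rm\label{normal form}
We fix $r\geq1$ with two properties. First, the eigenvalues of all local monodromies of $V$ lie in $\mu_r$. Second, at every $t_i$, the family has a projective strictly semistable model in the parameter $z_1=(t/t_i-1)^{1/r}$. This is possible by \cite{KKMS}. We use the formal parameter $z=z_1+\cdots$ defined by
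$$t=t_i\exp(z^r).$$
Let $H_i$ be the space of sections of $H$ over $\C((z))$ which are killed by a power of $\nabla_{z\partial_z}$, and let $N$ be the restriction of this operator to $H_i$. The pull-back of $H$ is then
\begin{equation}\label{trivialization}
H_i\otimes\C((z)),\qquad\nabla=d+N\,dz/z.
\end{equation}
The same construction applies to the cohomology in all degrees and to subconnections. It respects horizontal maps and tensor products. In particular, $N$ is skew for $\langle\ ,\ \rangle$.

We expand an $H$-valued form on $U$ as $\eta=\sum_n\eta_nz^n\,dz/z$ with $\eta_n\in H_i$. For the fixed form $\omega$, we write $\omega_{i,n}$, and only $n\geq1$ occur. The group $\mu_r$ acts on $H_i$, preserving $N$ and the pairing, and $\eta_n$ lies in the eigenspace determined by $n\bmod r$. The eigenspaces belonging to $n$ and $n'$ are orthogonal unless $r\mid n+n'$.
\end{art}

\begin{art}\rm\label{primes}
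All these data descend to a finitely generated subring $R\subset\C$. After localization, $R$ is smooth over $\Z$, the semistable models are strictly semistable relative to $R$, and the $t_i$ and their differences are units. For all but finitely many primes $\ell$, called {\it good}, we can embed $R$ into the ring of integers of a finite unramified extension $K_\ell$ of $\Q_\ell$. For every other $\ell$, we embed $R$ into some finite extension $K_\ell$ of $\Q_\ell$. We extend each embedding to an isomorphism $\C\cong\overline\Q_\ell$. Algebraic cycles and algebraic de Rham classes are transported by this isomorphism.

In the parameter $z_1$, the $n$-th coefficient of the trivialization \eqref{trivialization} is obtained from the preceding ones by inverting $n+{\rm ad}\,N$. Its denominator therefore divides a fixed power of $n!$. Hence the trivialization and its inverse converge on a punctured disc around $z=0$ which maps into $U$. After discarding finitely many good primes, they converge and are bounded by $1$ on $|z|^r\leq|\ell|^{1/2}$ for good $\ell$. With respect to a fixed basis of $H_i$, we get
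\begin{equation}\label{growth}
\|\omega_{i,n}\|\leq\ell^{n/2r}\quad\text{for good $\ell$},\qquad\|\omega_{i,n}\|\leq C_\ell^{\,n}\quad\text{for all $\ell$}.
\end{equation}

We write $d=d_0q$, where $q>1$ is a power of $\ell$ and $\ell\nmid d_0$. We call $q$ {\it large} if $\ell$ is good or if $q$ exceeds a bound depending on $\ell$. Finitely many times below, we will enlarge $R$, discard finitely many good primes or increase these bounds. This is always done independently of $d$. Every sufficiently large $d$ then has a large $q$. From now on, $q$ is large.
\end{art}

\begin{art}\rm\label{mellin}
Put $c:=1$ if $\ell\nmid r$, which we assume for good $\ell$. Otherwise, fix $c$ with $|\pi|\ell^{c-1}\geq|r|^{-1}$. The annulus
$$A:\quad|q\pi|\leq|z|^r\leq|q\pi|\,\ell^{c-1}$$
lies in the interior of the disc of \ref{primes}. Let $s\in q^{-1}\Z_\ell^\times$, let $0\leq j<r$ and put $B_j:=(j+N)/r$. For an $H_i$-valued form $\eta$ on $A$, the {\it Mellin coefficient} is
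\begin{equation}\label{def mellin}
M_j^s(\eta):=\sum_{k\in\Z}(-s)^{-k}(B_j)_k\,\eta_{j+rk}.
\end{equation}
If $j/r\in\Z_\ell$, then $\|(B_j)_k\|\,|\pi|^{-k}$ grows at most polynomially as $k\to\pm\infty$, because $j/r$ is rational and $N$ is nilpotent. Otherwise, $\|(B_j)_k\|$ is $O(|r|^{-k})$ for $k\geq0$ and is bounded for $k\leq0$. In both cases, \eqref{def mellin} converges, since $\eta$ is overconvergent on $A$. The identity $(B)_{k+1}=(B)_k(B+k)$ shows that
\begin{equation}\label{exact}
M^s_j\big(\nabla g+s\,g\,d(z^r)\big)=0
\end{equation}
for every $H_i$-valued function $g$ on $A$.

For $\delta\in Z_d$ and $\ell\nmid a$, we denote by $x_{ij}(a)\in H_i\otimes\C_\ell$ the coefficient $M_j^{a/d}$ of the form $\eta_a$ of \ref{zucker}, expanded at $t_i$. For $k\geq0$, we define linear forms on $H_i$ by
$$c_{ijk}(x):=\big\langle(1-B_j)_k\,x,\ \omega_{i,r(k+1)-j}\big\rangle.$$
They are defined over the fraction field of $R$.
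\end{art}

\begin{prop}\label{reciprocity}
Let $\delta\in Z_d$, $\ell\nmid a$ and $s=a/d$.
\begin{itemize}
\item[(a)] Let $L\subset H$ be a subconnection. If $x_{ij}(a)$ is orthogonal to $L_i\subset H_i$ for all $i,j$, then $\delta_a$ is orthogonal to $P_d(L)$.
\item[(b)] If $s\in J$, then $\displaystyle\sum_{i,j}\sum_{k\geq0}s^{-k}c_{ijk}(x_{ij}(a))=0$.
\end{itemize}
\end{prop}

\proof Let $\eta$ denote the form $\eta_a$, and put $D:=\nabla_{t\partial_t}$. Only the eigenspace of $-a$ pairs non-trivially with $\delta_a$. So consider a class in $P_d(L)$ represented by $\beta=u^{-a}g\,dt/t$, with $g$ a section of $L$ over $U$. For $x\in\Pone\setminus U$, let $g_x$ be a formal meromorphic section of $L$ with $(D-s)g_x=g$. Then
$$(\delta_a,\beta)=d\sum_x\Res_x\langle\eta,g_x\rangle.$$
We compare $g_x$ with the series $G:=\sum_{k\geq0}s^{-k-1}D^kg$.

At $x=0,\infty$, the residue depends only on a finite jet of $g_x$. On such jets, $D$ has eigenvalues in $\frac1r\Z$, and $|s|>|r|^{-1}$. Hence $G$ converges there to $-g_x$. At $t_i$, we have $D=(rz^r)^{-1}(z\partial_z+N)$. As $q$ is large, the disc of \ref{primes} contains a circle on which $|rsz^r|>1$, and $G$ converges on this circle. We apply the residue theorem to each rational form $\langle\eta,D^kg\rangle$ and sum over $k$. This gives
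$$(\delta_a,\beta)=\frac dr\sum_i\Res_z\langle\eta,\psi^{(i)}\rangle,\qquad\psi^{(i)}:=g_{t_i}+G.$$

The two-sided series $\psi^{(i)}=\sum\psi_nz^n$ has coefficients in $L_i\otimes\C_\ell$ and is killed by $D-s$. This means $(n+N)\psi_n=rs\,\psi_{n-r}$. Since $N$ is skew, we deduce
$$\langle y,\psi_{-j-rk}\rangle=\big\langle(-s)^{-k}(B_j)_k\,y,\ \psi_{-j}\big\rangle\qquad(y\in H_i,\ k\in\Z).$$
Therefore
\begin{equation}\label{local pairing}
(\delta_a,\beta)=\frac dr\sum_{i,j}\big\langle x_{ij}(a),\psi^{(i)}_{-j}\big\rangle,
\end{equation}
which proves (a).

For (b), we take $\beta=u^{-a}\omega$. The left hand side of \eqref{local pairing} vanishes by \ref{zucker}(c). At $t_i$, we have $g=\frac1r\sum_{n\geq1}\omega_{i,n}z^{n-r}$, and we may choose $g_{t_i}$ with only positive powers of $z$. So $\psi_{-j}^{(i)}$ is the coefficient of $z^{-j}$ in $G$, that is
$$\psi^{(i)}_{-j}=\frac1r\sum_{k\geq0}s^{-k-1}\Big(1+\frac{N-j}r\Big)_k\,\omega_{i,r(k+1)-j}.$$
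Inserting this in \eqref{local pairing} gives (b). \qed

\section{The action of inertia}

In this section, we compare the vectors $x_{ij}(a)$ for different values of $a$. We fix $i$ and a root $u_i$ of $u_i^d=t_i$.

\begin{art}\rm\label{curve}
We may assume $\ell^c\mid q$. Let $Y\to A$ be the $\mu_{\ell^c}$-cover
$$v^{\ell^c}=\exp(\ell^cz^r/q).$$
On $Y$, we have $|v-1|<1$ and $z^r=q\log v$. The formula $u=u_iv^{1/d_0}$ defines a morphism $Y\to U_d$.

Let $s\in q^{-1}\Z_\ell^\times$. Given an $H$-valued form on $Y$, we write its component in the $\mu_{\ell^c}$-eigenspace of $v^{qs}$ as $v^{qs}\eta$, and we apply $M^s_j$ to $\eta$. As $d\log v^{qs}=s\,d(z^r)$, formula \eqref{exact} shows that this defines a map
$$\mathcal M^s_j:H^1_\dR(Y,H)\longrightarrow H_i\otimes\C_\ell.$$
By construction,
\begin{equation}\label{restriction}
\mathcal M_j^{a/d}(\delta_a|_Y)=u_i^a\,x_{ij}(a).
\end{equation}
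If $s'/s\in1+\ell^c\Z_\ell$, then $v^{qs}=v^{qs'}\exp((s-s')z^r)$. The binomial theorem gives
$$\sum_{n\geq0}(-s')^{-k-n}(B_j)_{k+n}\frac{(s-s')^n}{n!}=(s'/s)^{B_j}(-s)^{-k}(B_j)_k.$$
Applying this term by term, we get
\begin{equation}\label{change}
\mathcal M_j^{s'}=(s'/s)^{B_j}\mathcal M^s_j\qquad(s'/s\in1+\ell^c\Z_\ell).
\end{equation}
\end{art}

\begin{art}\rm\label{action}
Let $\mathcal I$ be the inertia group of $K_\ell$ and let $\kappa:\mathcal I\to\Z_\ell^\times$ be the cyclotomic character. We choose a model of $(Y,H)$ over $K_\ell$, which gives a semilinear action of $\mathcal I$ on $H^1_\dR(Y,H)$.

If $\ell$ is not good, we use the coordinates $z,v$ and the $K_\ell$-structure of $H_i$. We put $\gamma_\sigma:=1$ for $\sigma\in\mathcal I$.

If $\ell$ is good, we choose $\rho$ with $\rho^r=q\pi$. We use the coordinates $Z,w$ given by $z=\rho Z$ and $v={\rm AH}(\pi w)$, where ${\rm AH}(y)=\exp(\sum_{k\geq0} y^{\ell^k}/\ell^k)$ is the Artin--Hasse series. Then $Y$ is defined by
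$$|w|\leq1,\qquad|Z|=1,\qquad Z^r=\pi^{-1}\log{\rm AH}(\pi w).$$
The last series lies in $\Z_\ell[[w]]$, is overconvergent, and is congruent to $w-w^\ell$ modulo $\ell$. So this model of $Y$ has a smooth and geometrically connected reduction. The connection $d+N\,dZ/Z$ on $H_i\otimes\mathcal O_Y$ is defined over $K_\ell$. We put $\gamma_\sigma:=\sigma(\rho)/\rho$. Then $\gamma_\sigma^r=\sigma(\pi)/\pi$ is the Teichm\"uller representative of $\kappa(\sigma)$. In particular, $\gamma_\sigma$ is a root of unity of order prime to $\ell$.

In both cases, $\sigma$ maps $z$ to $\gamma_\sigma z$ and $v$ to $v^{\gamma_\sigma^r}$. It follows from \eqref{def mellin} that
\begin{equation}\label{semilinear}
\mathcal M_j^{\gamma_\sigma^rs}(\sigma\alpha)=\gamma_\sigma^j\,\sigma\big(\mathcal M_j^s(\alpha)\big).
\end{equation}
\end{art}

\begin{art}\rm\label{HK}
We recall the facts about Hyodo--Kato cohomology that we need. They are due to Hyodo--Kato \cite{HK}, Tsuji \cite{Ts} and Beilinson \cite{Be} for proper varieties, and to Grosse-Kl\"onne \cite{GK} and Colmez--Nizio\l{} \cite{CN1}, \cite{CN2} for dagger spaces. The Hyodo--Kato isomorphism is normalized by $\log\ell=0$.
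\begin{itemize}
\item[(a)] For a smooth quasi-compact dagger space $S$ over $\C_\ell$, the finite dimensional space $H^*_\dR(S)$ has a $\Qb$-structure $H^*_\HK(S)$. It is compatible with pull-backs and cup products.
\item[(b)] If $S$ is defined over $K_\ell$, then $\mathcal I$ preserves $H^*_\HK(S)$ and acts on it linearly with open kernel. The action is trivial if $S$ is the generic fibre of a strictly semistable weak formal scheme over the integers of $K_\ell$.
\item[(c)] If $S$ is a smooth projective variety over $\overline\Q_\ell$, then $H^*_\HK(S)$ contains the classes of algebraic cycles.
\item[(d)] Let $K_\ell$ be unramified with ring of integers $W$, and let $\mathcal S$ be a projective strictly semistable family over $W[[z_1]]$, locally given by $x_1\cdots x_k=z_1$. Trivialize its Gauss--Manin connection as in \eqref{trivialization}. For $0<|z_1|<1$, the Hyodo--Kato structure of the fibre $\mathcal S_{z_1}$ is spanned by the values of the horizontal sections $\exp(-N\log z_1)y$, with $y$ rational over $K_\ell$.
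\end{itemize}
Statement (d) expresses the construction of the Hyodo--Kato isomorphism (\cite{HK}, \S5; \cite{Be}, \S1). Indeed, the logarithmic de Rham cohomology of $\mathcal S$ computes crystalline cohomology, and its Frobenius equivariant trivialization is the one in which the connection is constant. We may use $z$ instead of $z_1$ in (d), since $z/z_1$ has the value $1$ at the origin.
\end{art}

\begin{prop}\label{invariance}
There is a closed subgroup $\Sigma\subset\mathcal I$, independent of $d$ and $i$, which fixes $\delta|_Y$ for all $\delta\in Z_d$ and which has the following form. If $\ell$ is good, then $\Sigma=\mathcal I$. Otherwise, $\Sigma$ lies in the wild inertia group and $\kappa$ maps it isomorphically onto $1+\ell^{c'}\Z_\ell$ for some $c'\geq c+2$.
\end{prop}

\proof Let $S:=X\times_UY$. Since $Y$ is an affinoid curve, the Leray spectral sequence has two columns. Its first filtration step in $H^{2p}_\dR(S)$ is $H^1_\dR(Y,H)$. A cycle on $X_d$ extends to a smooth projective compactification. By \ref{HK}(a) and (c), the class $\alpha:=\delta|_Y$ lies in $H^{2p}_\HK(S)$.

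Suppose that $\ell$ is not good. Then $S$ is defined over $K_\ell$, compatibly with \ref{action}. Rescaling $z$ identifies the curves $Y$ for different $q$, together with the connections \eqref{trivialization}. So $\dim H^{2p}_\dR(S)$ does not depend on $d$. The cyclotomic polynomials of $\ell$-power order are irreducible over $\Qb$. By \ref{HK}(b), every element of wild inertia therefore acts on $H^{2p}_\HK(S)$ with order dividing a fixed power of $\ell$. Choose such an element whose image under $\kappa$ has infinite order. A sufficiently high $\ell$-power of it generates a closed subgroup $\Sigma$ as required.

Suppose now that $\ell$ is good. The space $S$ is the pull-back of $X$ by $z=\rho Z$, and this map is not defined over $K_\ell$. We compare $S$ with the pull-back $S'\to Y$ of $X$ by $z=\ell Z$. Under the latter map, $z_1$ becomes $\ell$ times a unit. Hence $S'$ has a strictly semistable model over the integers of $K_\ell$. By \eqref{trivialization}, the relative cohomology algebras of $S$ and $S'$ are both identified with $H_i^*\otimes\mathcal O_Y$, with connection $d+N\,dZ/Z$. So we may view $\alpha$ as a class $\alpha'\in H^1_\dR(Y,H)\subset H^{2p}_\dR(S')$. The action in \ref{action} is the one induced by the model of $S'$ over $K_\ell$. By \ref{HK}(b), it suffices to prove that $\alpha'\in H^{2p}_\HK(S')$.

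The class of the relative diagonal of $X/U$ is a $K_\ell$-rational element $\Delta\in H_i^*\otimes H_i^*$ killed by $N$. We regard it as a horizontal section of the relative cohomology of $T:=S\times_YS'$. Take $y\in Y$ with $Z(y)=1$. As $\log\rho=\log\ell=0$, statement \ref{HK}(d) shows that $\Delta(y)\in H^*_\HK(T_y)$. Moreover, $\Delta(y)$ is in the image of $H^*_\dR(T)$, and the restriction map is defined over $\Qb$. So $\Delta(y)$ is the restriction of some $\Gamma\in H^*_\HK(T)$. Since $Y$ is connected, $\Gamma$ restricts to $\Delta$ on all fibres.

The product of $\Gamma$ with a class in the first Leray step depends only on $\Delta$. The identity $(x\otimes1)\Delta=(1\otimes x)\Delta$ therefore gives
$${\rm pr}_2^*\alpha'\cup\Gamma={\rm pr}_1^*\alpha\cup\Gamma\in H^*_\HK(T).$$
The subspace $H^1_\dR(Y,H)$ of $H^{2p}_\dR(S')$ is the kernel of the restriction to a fibre, so it is defined over $\Qb$. On this subspace, the map $\beta\mapsto{\rm pr}_2^*\beta\cup\Gamma$ is defined over $\Qb$. It is injective, because $x\mapsto(1\otimes x)\Delta$ is a morphism of connections which is split by the trace on the first factor. We conclude that $\alpha'\in H^{2p}_\HK(S')$. \qed

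\begin{cor}\label{transport}
Let $\delta\in Z_d$. Let $0<a,a'<d$ be prime to $\ell$, with $a'\equiv a\bmod d_0$. Let $\sigma\in\Sigma$ satisfy $\kappa(\sigma)=a'/a$, and put $\beta:=\gamma_\sigma^{-r}a'/a$. Then
$$\sigma^{-1}\big(x_{ij}(a')\big)=\theta_i\,\gamma_\sigma^j\,\beta^{B_j}x_{ij}(a),\qquad\theta_i:=u_i^a\,\sigma^{-1}(u_i)^{-a'}.$$
\end{cor}

\proof The classes $[\zeta]^*\delta$ lie in $Z_d$, and $\sigma(\zeta^a)=\zeta^{a'}$ for $\zeta\in\mu_d$. By \eqref{eigen} and Proposition \ref{invariance}, we have $\sigma(\delta_a|_Y)=\delta_{a'}|_Y$. Now \eqref{restriction}, \eqref{change} and \eqref{semilinear} give
$$u_i^{a'}x_{ij}(a')=\beta^{B_j}\gamma_\sigma^j\,\sigma\big(u_i^ax_{ij}(a)\big).$$
We apply $\sigma^{-1}$, which fixes $\gamma_\sigma$ and $\beta^{B_j}$. \qed

\section{The orthogonality theorem}

We begin with a zero estimate. For an odd prime $\ell$ and $\ell\nmid n$, let $\lambda(n)\in\mathbb F_\ell$ be the residue of $\ell^{-1}\log n$. Up to sign, this is the Fermat quotient. It satisfies $\lambda(nn')=\lambda(n)+\lambda(n')$.

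\begin{lem}\label{zero}
Given $h,r,D\geq1$ and $\varepsilon>0$, there is $C$ with the following property. Let $\ell>C$ be prime. Let $w_1,\dots,w_h\in\Fb^\times$ be such that $w_i/w_{i'}$ has order $>C$ for $i\neq i'$. Let $P_1,\dots,P_h\in\Fb[T^{\pm1},Q]$ be not all zero, with all exponents between $-D$ and $D$. Then every interval in $(0,\ell)$ of length at least $\varepsilon\ell$ contains an integer $n$ such that
$$\sum_iw_i^nP_i(\xi,\lambda(n))\neq0\qquad\text{for all $\xi\in\Fb$ with $\xi^r=n$}.$$
\end{lem}

\proof Suppose that $\lambda$ is constant on a set of integers in $(0,\ell)$. The products of two of them lie in $(0,\ell^2)$ and in one coset of the subgroup of order $\ell-1$ of $(\Z/\ell^2\Z)^\times$. By the divisor bound, the set has at most $\ell^{1/2+o(1)}$ elements.

If the lemma is false, we take an ultraproduct of counterexamples with $C\to\infty$. We get a field of characteristic $0$, polynomials $P_i$ over it, and a non-standard interval. Every $n$ in this interval has an $r$-th root $\xi_n$ for which the sum vanishes. We may assume that $P_1\neq0$ and that no negative powers of $T$ occur. Let $P^*(Q)$ be the leading coefficient of $P_1$ in $T$.

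Let $\mathcal G$ be the set of numbers $g=2^a/3^b$ with $a,b\geq1$ and $1\leq g^r\leq1+\varepsilon/2$. It is infinite, and $a=O(b)$ on it. We choose a non-standard integer $\nu$ in the first half of the interval such that
\begin{itemize}
\item[(i)] $\nu$ is divisible by every standard power of $3$;
\item[(ii)] $(w_i/w_{i'})^{k\nu}\neq1$ for $i\neq i'$ and all standard $k\geq1$;
\item[(iii)] $P^*\big(\lambda(\nu)+ra\lambda(2)-rb\lambda(3)\big)\neq0$ for all $2^a/3^b\in\mathcal G$.
\end{itemize}
Finitely many conditions (i) define a set of positive density. Each condition in (ii) or (iii) excludes a set of density zero. So $\nu$ exists by countable saturation.

Let $L$ be the field generated over $\Q$ by $\mu_r$, by the coefficients of the $P_i$, and by $w_i^\nu$, $\xi_\nu$, $\lambda(\nu)$, $\lambda(2)$, $\lambda(3)$. For $g\in\mathcal G$, the integer $n=g^r\nu$ lies in the interval. We have $\xi_n\in g\xi_\nu\mu_r$, and hence $P_i(\xi_n,\lambda(n))\in L$. Moreover, $w_i^n$ is a $3^{rb}$-th root of $(w_i^\nu)^{2^{ra}}$.

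As $L$ is finitely generated, (ii) shows that the $w_i^\nu$ are distinct modulo $3^{rb}$-th powers of $L^\times$ for large $b$. Since $3$ is odd, this remains true over $L(\mu_{3^{rb}})$. By Kummer theory, the $w_i^n$ are linearly independent over $L$. Therefore $P_1(\xi_n,\lambda(n))=0$ for large $b$.

On an infinite subset of $\mathcal G$, the root of unity $\xi_n/(g\xi_\nu)$ is constant. On this subset, we obtain an equation $\sum_kR_k(a,b)g^k=0$ with fixed polynomials $R_k$ over $L$. Its leading coefficient is non-zero by (iii). We expand the coefficients of the $R_k$ in a basis of their span over $\Q$. Then $g$ is a root of an integer polynomial whose leading coefficient is non-zero and of size $b^{O(1)}$. This coefficient is divisible by $3^b$, which is impossible for large $b$. \qed

\vspace{3mm}

Let $L_\omega\subset H$ be the smallest subconnection in which $\omega$ takes its values. We can now prove the {\it orthogonality theorem}:

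\begin{thm}\label{orthogonality}
Assume that $t_i/t_{i'}$ is not a root of unity for $i\neq i'$. Let $d$ be sufficiently large, let $\delta\in Z_d$, and let $a$ be prime to $d$ with $a/d$ in the middle third of $J$. Then $\delta_a$ is orthogonal to $P_d(L_\omega)$.
\end{thm}

\proof We write $d=d_0q$ with $q$ large, and we put $s:=a/d$ and $x_{ij}:=x_{ij}(a)$. For $k\geq0$ and $0\leq b<m$, let
$$y_{ijkb}:=s^{-k}c_{ijk}(N^bx_{ij})/b!.$$
It is enough to show that all these numbers vanish. Indeed, $(1-B_j)_k$ is an invertible polynomial in $N$. So their vanishing gives $\langle x_{ij},N^b\omega_{i,n}\rangle=0$ for $n\equiv-j\bmod r$. For the other $n$, this holds by \ref{normal form}. The span of the $N^b\omega_{i,n}$ defines a subconnection of \eqref{trivialization} which contains $\omega$. Hence this span contains $(L_\omega)_i$, and Proposition \ref{reciprocity}(a) applies.

Assume that some $y_{ijkb}$ is non-zero. Choose $k_0$ such that, for each $i,j$, the forms $c_{ijk}\circ N^b$ with $k\leq k_0$ span all the forms $c_{ijk}\circ N^b$. We choose a basis among them and enlarge $R$ so that it contains their coefficients and the inverse of a non-zero maximal minor. Put $y^*:=\max_{k\leq k_0}|y_{ijkb}|>0$. By \eqref{growth}, we have for $k>k_0$
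\begin{equation}\label{tail}
|y_{ijkb}|\leq|q|^{k-k_0}\,\widetilde C_\ell^{\,k+1}\,y^*,
\end{equation}
where $\widetilde C_\ell$ does not depend on $d$, and $\widetilde C_\ell=\ell^{1/2}$ for good $\ell$.

Let $3\varepsilon$ be the length of $J$. We consider $a'=a+\nu d_0$ for integers $0\leq\nu<\varepsilon q$, so that $a'/d\in J$. Suppose that $a'/a=\kappa(\sigma)$ with $\sigma\in\Sigma$. We apply $\sigma^{-1}$ to the equation of Proposition \ref{reciprocity}(b) for $a'$. As $a'/d=\gamma_\sigma^r\beta s$, Corollary \ref{transport} gives
\begin{equation}\label{key}
\sum_i\theta_i\sum_{j,k,b}\gamma_\sigma^{j-rk}\,\beta^{j/r-k}(\log\beta)^b\,y_{ijkb}=0.
\end{equation}

\vspace{2mm}
\noindent{\it First case: $\ell$ is good.} Here $\sigma$ exists whenever $\ell\nmid a'$. We scale the $y_{ijkb}$ so that $\max|\ell^by_{ijkb}|=1$, and we reduce \eqref{key} modulo the maximal ideal. By \eqref{tail}, the terms with $k>2k_0+2m+1$ disappear.

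Put $\alpha:=a/d_0\in\Z_\ell^\times$. We restrict $\nu$ to a subinterval of $[0,\varepsilon\ell)$ on which
$$\alpha+\nu=n+\ell\alpha_1,$$
where $\alpha_1\in\Z_\ell$ is fixed and $n$ runs through an interval in $(0,\ell)$ of length at least $\varepsilon\ell/3$. In $\Fb$, we have
$$\beta=1,\qquad\gamma_\sigma^r=n/\alpha,\qquad\ell^{-1}\log\beta=\lambda(n)+\alpha_1/n+{\rm const}.$$
Since $t_i$ is a unit, $u_i^q$ is unramified. So $\sigma^{-1}(u_i)/u_i\in\mu_q$, and $\theta_i$ reduces to $w_i^\nu$, where $w_i$ is the reduction of $u_i^{-d_0}$. Fix an $r$-th root of $\alpha$ and put $\xi:=\gamma_\sigma\alpha^{1/r}$, so that $\xi^r=n$ in $\Fb$. The reduction of \eqref{key} becomes
$$\sum_iw_i^nP_i(\xi,\lambda(n))=0.$$
The $P_i\in\Fb[T^{\pm1},Q]$ do not depend on $n$, and their exponents are bounded independently of $\ell$ and $d$. They are not all zero. Indeed, the monomials $T^{j-rk}Q^b$ are distinct, and $Q\mapsto Q+\alpha_1T^{-r}+{\rm const}$ is an automorphism of $\Fb[T^{\pm1},Q]$.

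Let $C$ be the constant which Lemma \ref{zero} attaches to these bounds. We may assume that all good primes exceed $C$. We may also assume that $(t_i/t_{i'})^k-1$ is a unit of $R$ for $i\neq i'$ and $1\leq k\leq C$. As $w_i^{-q}$ is the reduction of $t_i$, the ratios $w_i/w_{i'}$ then have order $>C$. This contradicts Lemma \ref{zero}.

\vspace{2mm}
\noindent{\it Second case: $\ell$ is one of the finitely many other primes.} We normalize $y^*=1$ and derive a contradiction for $q\to\infty$. The implicit constants below do not depend on $d$, $a$ or $\delta$.

Let $\tau$ be a topological generator of $\Sigma$. As $\tau$ lies in wild inertia, we have $\tau(u_i)/u_i\in\mu_q$. Choose a root of unity $\zeta_i$ of $\ell$-power order with $\zeta_i^{\kappa(\tau)-1}=\tau(u_i)/u_i$. Then $\tilde u_i:=u_i/\zeta_i$ is fixed by $\Sigma$, and $\tilde u_i^d\in t_i\,\mu_{\ell^{c'}}$. For $\ell^{c'}\mid\nu$, there is $\sigma\in\Sigma$ with $\kappa(\sigma)=a'/a=\beta$. For this $\sigma$, we find $\theta_i=\tilde u_i^{-\nu d_0}$. So \eqref{key} reads
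\begin{equation}\label{wild}
\sum_i\tilde u_i^{-\nu d_0}\,G_i(1+\nu d_0/a)=0,\qquad G_i(\beta):=\sum_{j,k,b}\beta^{j/r-k}(\log\beta)^by_{ijkb}.
\end{equation}
By \eqref{tail}, the terms with $k>k_0$ contribute $O(|q|)$ to $G_i$, and the $G_i$ are uniformly Lipschitz on $1+\ell^{c'}\Z_\ell$.

Fix a power $q_0$ of $\ell$ with $h/q_0<\varepsilon$. We use \eqref{wild} for
$$\nu=\nu_0+\nu_1q/q_0,\qquad0\leq\nu_0<q/q_0,\quad\ell^{c'}\mid\nu_0,\quad0\leq\nu_1<h.$$
Replacing $\nu$ by $\nu_0$ in the argument of $G_i$ changes its value by $O(|q|)$. The numbers $\tilde u_i^{-d/q_0}$ lie in a fixed finite set. They are pairwise distinct, because no $t_i/t_{i'}$ is a root of unity. Also, $|\tilde u_i^{\nu_0d_0}|=|t_i|^{\nu_0/q}$ is bounded above and below. Inverting the Vandermonde matrix in $\nu_1$, we get $G_i(1+\nu_0d_0/a)=O(|q|)$ for each $i$.

These arguments represent all classes of $1+\ell^{c'}\Z_\ell$ modulo $q/q_0$. Hence $G_i=O(|q|)$ uniformly on $1+\ell^{c'}\Z_\ell$. The finitely many functions $\beta^{j/r-k}(\log\beta)^b$ with $k\leq k_0$ are linearly independent on this group, since the exponents $j/r-k$ are distinct. All norms on their span are equivalent, so $y^*=O(|q|)$. This contradicts $y^*=1$. \qed

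\section{The finiteness theorem}

We now combine the orthogonality theorem with the lemmas of \S2. Afterwards, we apply the result to varieties over function fields.

\vspace{3mm}
\noindent{\bf Proof of Theorem \ref{main}: \/} Pull-back embeds $A^p(X_d)$ into $A^p(X_{d'})$ for $d\mid d'$, and its image is the space of invariants under the group of $U_{d'}/U_d$. So it suffices to bound $\dim A^p(X_d)$ for each $p$. We may then take for $d_1$ an integer at which all these dimensions are maximal. The quotient $A^p(X_d)/Z_d$ embeds into the cohomology of a fibre, so it suffices to bound $\dim Z_d$.

We may assume that no $t_i/t_{i'}$ is a root of unity. Indeed, restriction to a smaller $U$ is injective on $Z_d$. So we may shrink $U$ until it is stable under $\mu_n$, and then compose $f$ with $t\mapsto t^n$. For suitable $n$, the new family has the required property. Its base change of degree $dn$ contains $X_d$ as a union of components.

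A character of order $d'$ which occurs in $Z_d\otimes\C$ already occurs in $Z_{d'}\otimes\C$. It is therefore enough to show that $\delta_a=0$ for all sufficiently large $d$, all $\delta\in Z_d$ and all $a$ prime to $d$.

We write $1\in\mathcal A_\C$ as a sum of primitive idempotents defined over a number field $E$, which we take to be stable under complex conjugation. Let $\mathcal P$ be the finite set formed by these idempotents and their complex conjugates. For $e\in\mathcal P$, let $e^*$ be its adjoint for $\langle\ ,\ \rangle$. Whenever $F^p(e^*V_\C)$ carries a form as in Lemma \ref{forms}, we fix such a form $\omega_e$ and its interval $J_e$. These choices do not depend on $d$.

Suppose that $\delta_a\neq0$. Then $e\delta_a\neq0$ for some $e\in\mathcal P$, and $P_d(e^*V_\C)\neq0$ by duality. Since $\delta$ is rational, we may replace $(e,a)$ by $(\bar e,-a)$. By Lemma \ref{forms}, we may thus assume that $\omega_e$ exists.

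Choose $n_E$ such that $\Q(\mu_{n_E})$ contains the maximal abelian subfield of $E$. We apply automorphisms of $\C/E$ to the coefficients in Betti cohomology. This shows that $e\delta_{a'}\neq0$ for all $a'$ prime to $d$ with $a'\equiv a\bmod\gcd(d,n_E)$. By inclusion--exclusion, an interval in $(0,d)$ of length $\varepsilon d$ contains at least $\varepsilon\phi(d)/n_E-d^{o(1)}$ such $a'$, where $\phi$ is Euler's function. For large $d$, we may therefore assume that $a/d$ lies in the middle third of $J_e$.

By Theorem \ref{orthogonality}, $\delta_a$ is orthogonal to $P_d(L)$, where $L:=L_{\omega_e}$ is a non-zero local subsystem of $e^*V_\C$. Let $\varphi\in\mathcal E_\C$ be a projector with kernel $L^\perp$. Its adjoint has image $L$, so $\varphi\delta_a=0$ by \ref{zucker}(a). Since $L^\perp\supset\ker e$, we have $\varphi=\varphi e\neq0$. Lemma \ref{primitive} gives $e\delta_a=0$, which is a contradiction. \qed

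\begin{art}\rm
Let $K$ be the function field of a complex curve, let $t\in K$ be non-constant and let $K_d:=K(t^{1/d})$. A smooth projective variety $W$ over $K$ is also smooth and projective over $\C(t)$. It spreads out to a morphism $f$ as above, and $W_{K_d}$ is a union of components of the generic fibre of $X_d$. A homologically trivial cycle on $W_{K_d}$ defines a normal function. We call a normal function {\it constant} if it comes from the intermediate Jacobian of the fixed part of the variation over $K_d$.
\end{art}

\begin{cor}\label{normal}
For every $p$, the group of normal functions of homologically trivial cycles of codimension $p$ on $W_{K_d}$ has rank bounded independently of $d$, modulo the constant ones.
\end{cor}

\proof The rational cohomology class of such a normal function is the class of the cycle in $Z_d$. An admissible normal function with trivial rational class has a constant multiple (see \cite{Sa}). So the claim follows from Theorem \ref{main}. \qed

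\begin{cor}\label{MW}
For every abelian variety $W$ over $K$, the rank of $W(K_d)$ modulo the complex points of the $K_d/\C$-trace is bounded independently of $d$.
\end{cor}

\proof Apply Corollary \ref{normal} to the zero-cycles $(P)-(0)$. \qed

\begin{cor}\label{correspondences}
Let $T$ be a smooth projective complex variety. The linear maps $H^*(T,\Q)\to H^*(X_d,\Q)$ induced by algebraic correspondences span a space of dimension bounded independently of $d$.
\end{cor}

\proof Apply Theorem \ref{main} to $T\times X\to U$, in all codimensions. \qed

\begin{rem}\rm
Algebraicity of the classes was used only in \ref{zucker}(b) and \ref{HK}(c). The second property is not known for arbitrary Hodge classes. So we do not obtain the analogue of Theorem \ref{main} for all Hodge classes, although it would follow from the Hodge conjecture. The proof gives no explicit value for $d_1$.
\end{rem}

\end{document}
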